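\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\J{{\mathcal J}}
\def\cG{{\mathcal G}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\e{\varepsilon}
\def\HD{\operatorname{HD}}
\def\BD{\operatorname{BD}}
\def\HypDim{\operatorname{HypDim}}
\def\area{\operatorname{area}}
\def\dist{\operatorname{dist}}
\def\depth{\operatorname{depth}}
\def\Crit{\operatorname{Crit}}

\begin{document}

\title[Hyperbolic dimension gap and escape rates]{Hyperbolic dimension gap and escape rates for rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avila and Lyubich asked whether the hyperbolic dimension of a rational function equals the Hausdorff dimension of its Julia set whenever this set has zero area. We show that it does as soon as the area of the set of points not captured by the attracting cycles after $n$ steps decays like some power of $n$. The box dimension then exists and has the same value. Nothing is assumed about the critical orbits, which may be dense in the Julia set. The main step is a weighted Bishop--Jones theorem, valid for every rational function with an attracting cycle.
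\end{abstract}

\maketitle

\section{Introduction}

The hyperbolic dimension $\HypDim(f)$ of a holomorphic map never exceeds the Hausdorff dimension $\HD(\J_f)$ of its Julia set. We show that, for a rational function, a gap between the two forces orbits to leave the vicinity of $\J_f$ extremely slowly.

Let $f$ be a rational function of degree at least two with at least one attracting cycle, for instance a polynomial. Let $V$ be an open neighbourhood of the attracting cycles that is relatively compact in the union of their basins. Let $\tau(x)\in[0,\infty]$ be the first time at which the orbit of $x$ enters $V$, and put $A_n=\{\tau>n\}$. We write $\BD$ and $\underline{\BD}$ for the box and lower box dimensions.

\begin{thm}\label{main}
If $\area(A_n)=O(n^{-a})$ for some $a>0$, then $\BD(\J_f)$ exists and
\begin{equation}\label{equal}
\HypDim(f)=\HD(\J_f)=\BD(\J_f).
\end{equation}
If this bound holds only for infinitely many $n$, then \eqref{equal} holds with $\underline{\BD}$ in place of $\BD$. In particular,
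$$\HypDim(f)<\HD(\J_f)\quad\Longrightarrow\quad \area(A_n)=n^{-o(1)}.$$
\end{thm}

Following Shishikura \cite{Sh}, $\HypDim(f)$ is the supremum of the Hausdorff dimensions of the compact forward invariant sets on which $f$ is uniformly expanding. Avila and Lyubich \cite{AL1,AL2} found Feigenbaum polynomials with a dimension gap. Their Julia sets have positive area, and it is suggested in \cite{AL2} that no rational function whose Julia set has zero area can have a gap. Mayer and Urba\'nski \cite{MU} showed that the analogous statement is false for entire functions, even for hyperbolic ones with $\HD(\J_f)<2$.

Equality is known for geometrically finite maps \cite{Mc}, under summability or backward contraction conditions \cite{GS,RS}, and for Feigenbaum and related maps with Julia sets of zero area \cite{AL1}. All these results use some control of the critical orbits. Theorem \ref{main} uses none.

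The theorem follows from an estimate for the Poincar\'e series. For Kleinian groups, Bishop and Jones \cite{BJ} identified its critical exponent with the dimension of the conical limit set. For a general rational function, the best estimate we know of says that its terms grow subexponentially when the exponent exceeds $\HypDim(f)$ \cite{Pr,PRS}. We replace this by summability against any power weight. Let $P$ be the closure of the union of the orbits of the critical values, and let
$$\depth(x)=1+\sup_{j\ge0}\log^+\frac1{\dist(f^j(x),\Crit(f)\cap\J_f)}.$$

\begin{thm}\label{series}
Let $f$ be any rational function of degree at least two, let $z\notin P$ lie in an attracting basin, and let $t>\HypDim(f)$. Then
\begin{enumerate}
\item $\displaystyle\sum_{n\ge1}n^{-\e}\sum_{f^n(y)=z}|(f^n)'(y)|^{-t}<\infty$ for every $\e>0$;
\item $\displaystyle\sum_{n\ge1}\ \sum_{f^n(y)=z}\depth(y)^{-A}\,|(f^n)'(y)|^{-t}<\infty$ for some $A>0$.
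\end{enumerate}
\end{thm}

The series in (1) diverges for $t<\HypDim(f)$, by Fact \ref{pressure} below. So its critical exponent is $\HypDim(f)$ for every $\e>0$. We also obtain two further criteria. The second is a weak form of the leanness condition of \cite{AL1}.

\begin{thm}\label{further}
Suppose that $\area(\J_f)=0$ and that the Fatou set is the union of the attracting basins. Then \eqref{equal} holds if either
\begin{enumerate}
\item $\tau(x)=O(\dist(x,\J_f)^{-B})$ on the Fatou set for some $B>0$, or
\item $\area\{\depth>\ell\}=O(\ell^{-B})$ for every $B>0$.
\end{enumerate}
\end{thm}

These results do not settle the question of Avila and Lyubich in full. When the Fatou set consists of attracting basins, zero area means that $\area(A_n)\to0$, and we need a rate. We do not remove the weights in Theorem \ref{series}, and parabolic basins and rotation domains are excluded by the hypotheses of Theorems \ref{main} and \ref{further}.

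The difficulty is that, when a critical orbit is dense in $\J_f$, no disk meeting $\J_f$ carries all inverse branches. In Section \ref{s3} we do without univalence. We pull back finite configurations of points and show that a two-point invariant is almost preserved for most of them. This allows us to build a tree, in the spirit of \cite{BJ}, and proves Theorem \ref{series}(2). In Section \ref{s4} we show that the depth of an orbit is subpolynomial in its length and its derivative. There we use hyperbolic metrics with cusps, and then with cone points, placed along the orbit. Comparing hyperbolic areas before and after adding the critical values is the idea of Ye's new proof of Sullivan's theorem \cite{Ye}. Related lower bounds for derivatives of unicritical maps are in \cite{LPS}, and a different two-point quantity is used at exponent one in \cite{GX}. The passage from the series to box dimension follows Bishop \cite{Bi}.

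\subsection{Notation}
We write $h=\HypDim(f)$, which is positive, and $\D(a,\rho)$ for the open disk with center $a$ and radius $\rho$. The relation $X\preceq Y$ means $X\le CY$ with a constant $C$ independent of the variable quantities, and $X\asymp Y$ means $X\preceq Y\preceq X$. In Sections 1 and 5 the metric is spherical. Elsewhere it is Euclidean.

\section{Trees of preimages and inverse branches}

\subsection{General definitions}
In Sections 2--4 we assume that $\infty$ is an attracting fixed point, with immediate basin $\Omega$. A point $z$ of its basin is \emph{admissible} if $z\notin P$ and $z$ is neither a critical point nor a pole. Fix such a point and let $T=\bigcup_{n\ge0}f^{-n}(z)$. This set is bounded and accumulates only on $\J_f$. Each $y\in T$ determines the integer $n=n(y)$ with $f^n(y)=z$. We put
$$r(y)=|(f^n)'(y)|^{-1},\qquad d(y)=\min\{1,\dist(y,\Crit(f))\},$$
$$s(y)=\frac{r(y)}{d(y)},\qquad D(y)=1+\max_{0\le j\le n}\log\frac1{d(f^j(y))}.$$

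A small disk around $z$ misses $P$ and its own forward images. Its pullbacks are thus univalent and pairwise disjoint. By Koebe's theorem there is $c_0>0$ such that the disks $\D(y,c_0r(y))$, $y\in T$, are pairwise disjoint and contain no critical point. Hence, for distinct $y,y'\in T$,
\begin{equation}\label{basic}
r(y)\preceq d(y),\qquad c_0r(y)\le|y-y'|.
\end{equation}
Comparing areas, and integrating $d(x)^{-2}$ over these disks, we get
\begin{gather}
\#\{y\in T\cap\D(a,R):r(y)\ge\rho\}\preceq(R/\rho)^2\qquad(\rho\le R),\label{count}\\
\sum_{y\in T,\ d(y)\ge e^{-L}}s(y)^2\preceq L\qquad(L\ge1).\label{logarea}
\end{gather}

Koebe's theorem also gives the following.

\begin{fact}\label{lift}
Let $\gamma$ be a path in the basin of $\infty$ that avoids $P$ and joins two admissible points. If a lift of $\gamma$ by $f^n$ joins $y$ to $y'$, then
$$|(f^n)'(y')|\asymp|(f^n)'(y)|,\qquad |y-y'|\preceq|(f^n)'(y)|^{-1},\qquad d(y')\asymp d(y),$$
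with constants that depend only on $\gamma$.
\end{fact}

\begin{fact}[\cite{Pr}, {\cite[Theorem A]{PRS}}]\label{pressure}
For $t>0$ we have
$$\limsup_{n\to\infty}\frac1n\log\sum_{f^n(y)=z}r(y)^t>0\quad\text{if and only if}\quad t<h.$$
\end{fact}

In the sources this is stated for $z$ outside a set of Hausdorff dimension zero. It extends to every admissible $z$ by Fact \ref{lift}.

For distinct $x,x'\in T$ we define the two-point invariant
$$I(x,x')=\frac{r(x)r(x')}{|x-x'|^2}.$$
By \eqref{basic},
\begin{equation}\label{Ibounds}
|x-x'|\preceq\frac{r(x)}{I(x,x')},\qquad r(x')\ge c_0^2\,I(x,x')\,r(x).
\end{equation}
By compactness of the class of normalized univalent functions, there is an absolute constant $C_0$ such that
\begin{equation}\label{kernel}
\left|\frac{g'(x)g'(x')}{(g(x)-g(x'))^2}-\frac1{(x-x')^2}\right|\le\frac{C_0}{\rho^2}
\end{equation}
whenever $g$ is univalent on $\D(a,\rho)$ and $x,x'\in\D(a,\rho/2)$.

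Fix $\Theta\ge2$ with $\Theta^2\ge128C_0$ and put $\e_j=2^{-j}/32$. For a disk $U=\D(\zeta,\rho)$ write $U'=\D(\zeta,\rho/2)$ and $\hat U=\D(\zeta,\Theta\rho)$. If $g$ is a univalent inverse branch of an iterate on $\hat U$, then \eqref{kernel} shows that for $x,x'\in T\cap U$,
\begin{equation}\label{univalent}
|x-x'|\le2^{1-j}\rho\quad\Longrightarrow\quad I(g(x),g(x'))\ge(1-\e_j)I(x,x').
\end{equation}

\subsection{Two families of inverse branches}
Fix $\ell_0$ such that $(2\deg f-2)2^{1-\ell_0}\le1/2$. The first lemma is standard; compare \cite{DR}.

\begin{lem}\label{ifs}
Let $0<h_0<h$. There is a disk $U=\D(\zeta,\rho)$ with $\zeta\in\partial\Omega$ and $\rho\le1/2$, such that $\hat U$ misses $f^j(\Crit(f))$ for $1\le j\le\ell_0$, and the following holds. For arbitrarily small $\sigma>0$ there are $l\ge1$ and $M\ge\sigma^{-h_0}$ univalent branches $\psi_1,\dots,\psi_M:\hat U\to U'$ of $f^{-l}$, with disjoint images and $\sigma\le|\psi_i'|\le1/2$ on $U$.
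\end{lem}

\begin{proof}
Take a hyperbolic set $X$ and $h_1$ with $h_0<h_1<\HD(X)$. There is $\rho_0>0$ such that, for all $x\in X$ and $n\ge0$, the branch of $f^{-n}$ sending $f^n(x)$ to $x$ is univalent on $\D(f^n(x),2\rho_0)$. Cover $X$ by finitely many disks $B_i$ of radius $\rho_0/2$ centered in $X$. Some iterate $f^{l_1}$ maps every $B_i$ over $\J_f$. For $\zeta\in\partial\Omega$ outside a finite set and $\rho$ small, we thus have univalent branches $g_i:\hat U\to B_i$ of $f^{-l_1}$.

Some iterate $f^{l_2}$ maps $U'$ over $\J_f$, and it has finitely many critical values. Hence there is a disk $B$ with $\HD(X\cap B)>h_1$ whose double carries a univalent branch $g$ of $f^{-l_2}$ into $U'$.

For arbitrarily small $\sigma_1$, the set $X\cap B$ contains $\sigma_1^{-h_1}$ points that are $\sigma_1$-separated. For each such point $x$, let $n\preceq\log(1/\sigma_1)$ be the first time with $|(f^n)'(x)|\ge C/\sigma_1$. For a large constant $C$, the corresponding branch $\phi$ maps $\D(f^n(x),\rho_0)$ into $\D(x,\sigma_1/2)$. If $f^n(x)\in B_i$, the map $g\circ\phi\circ g_i$ has derivative $\asymp\sigma_1$ on $U$. Keep the maps with the most frequent value of $n$, and let $\sigma$ be a small constant multiple of $\sigma_1$.
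\end{proof}

\begin{lem}\label{chi}
Let $U$ be as in Lemma \ref{ifs} and let $z\in U'\cap\Omega$ be admissible. There is $C_1\ge2$ with the following property. For every $k\ge1$ there is a set $\cX_k$ of at least $2^{k-1}$ univalent branches of $f^{-k}$ on $\hat U$, and for all $\chi\in\cX_k$ and $y\in T$ there is a point $y_\chi\in f^{-n(y)}(\chi(z))$, such that
\begin{gather*}
C_1^{-k}\le r(y_\chi)/r(y)\le C_1^k,\qquad|y_\chi-y|\le C_1^kr(y),\\
d(f^i(y_\chi))\ge C_1^{-k}d(f^i(y))\quad\text{for }0\le i\le n(y).
\end{gather*}
\end{lem}

\begin{proof}
Let $p\ge2$ be the degree of $f$ on $\Omega$. Let $\cX_k$ consist of the univalent branches with $\chi(z)\in\Omega$. We count them as in \cite{FLM,Ly}. Their images are disjoint, so at most $2\deg f-2$ of them contain a critical value, and none does if $k<\ell_0$. Each of the others yields $p$ elements of $\cX_{k+1}$. By the choice of $\ell_0$ we get $\#\cX_k\ge p^k/2$.

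Join $z$ to its $p$ preimages in $\Omega$ by paths $\gamma_1,\dots,\gamma_p$ in $\Omega\setminus P$. By induction on $k$, each point of $f^{-k}(z)\cap\Omega$ is joined to $z$ by a concatenation of $k$ lifts of these paths. Take this concatenation for $\chi(z)$, lift it by $f^{n(y)}$ starting at $y$, and let $y_\chi$ be the endpoint. The estimates follow from $k$ applications of Fact \ref{lift}.
\end{proof}

\section{Poincar\'e series}\label{s3}

\subsection{Shadowing}
For $y\in T$ and $n\le n(y)$, call
$$S_n(y)=\sum_{i=0}^{n-1}s(f^i(y))^2$$
the \emph{cost} of $y$. A backward orbit of small cost is accompanied by backward orbits of the neighbouring points, whether or not the inverse branch extends to these points.

\begin{lem}\label{shadow}
There is $c_1>0$ with the following property. Let $x,x'\in T$ be distinct, $y\in f^{-n}(x)$ and $0<\theta\le1/2$. If $S_n(y)\le c_1\theta I(x,x')^2$, then there is $y'\in f^{-n}(x')$ such that
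$$I(y,y')\ge(1-\theta)I(x,x')\quad\text{and}\quad d(f^i(y'))\ge\tfrac12d(f^i(y))\ \text{ for }0\le i<n.$$
\end{lem}

\begin{proof}
Let first $n=1$, and write $I=I(x,x')$. The map $f$ is univalent on $\D(y,\eta d(y))$ for a constant $\eta\in(0,1)$. By \eqref{Ibounds},
$$|x-x'|\preceq\frac{r(x)}I=\frac{s(y)}I\,d(y)|f'(y)|.$$
If $s(y)/I$ is small enough, Koebe's theorem gives $y'\in f^{-1}(x')$ with $|y'-y|\preceq d(y)s(y)/I$, and so $|y'-y|<\eta d(y)/2$. Apply \eqref{kernel} to $f$ and use $r(y')\preceq|y-y'|$. This yields
$$|I(y,y')-I|\preceq\frac{r(y)r(y')}{d(y)^2}\preceq\frac{s(y)^2}I.$$
For general $n$ we repeat this step along the backward orbit. As long as the invariant stays above $I/2$, the next step can be made, and the total change is $\preceq S_n(y)/I\le c_1\theta I$. For small $c_1$ this is at most $\theta I$, which closes the induction.
\end{proof}

\subsection{Counting shallow preimages}

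\begin{prop}\label{shallow}
Let $t>h$. There are a disk $U$ centered in $\J_f$, an admissible point $z\in\Omega$ and $\e>0$ such that, for all small $r>0$,
$$\#\{y\in T\cap U':\ r\le r(y)<2r,\ D(y)\le r^{-\e}\}\le r^{-t}.$$
\end{prop}

\begin{proof}
\emph{Step 1: parameters.} Choose $\eta\in(0,h)$ and $\kappa\in(0,1)$ so small that, with $h_0=h-\eta$ and $t'=h+\eta$,
\begin{equation}\label{E}
E:=8\Bigl(\frac{(1+\eta)t'}{h_0}-1\Bigr)+(1+\kappa)t'-t+2\kappa<0.
\end{equation}
Take $U=\D(\zeta,\rho)$ from Lemma \ref{ifs}, and $z$ and $C_1$ from Lemma \ref{chi}. Put $\e=\kappa/(4\log_2C_1)$. Fix $\sigma$ and $\psi_1,\dots,\psi_M$ as in Lemma \ref{ifs}, with $M\ge16^4$ and $c_0^2\sigma/4\ge\sigma^{1+\eta}$.

Suppose that the conclusion fails for some $r$, which we may take as small as we wish. Put $R=r^{1-\kappa}$. By \eqref{count}, the set being counted contains a subset $Y$ of $N\succeq r^{-t+2\kappa}$ points at mutual distances greater than $2R$. Let $k=\lceil2\e\log_2(1/r)\rceil$. Then
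\begin{equation}\label{k}
\#\cX_k\ge\tfrac12r^{-2\e},\qquad r(y_\chi)\ge4r^{1+\kappa},\qquad|y_\chi-y|<R/2
\end{equation}
for all $y\in Y$ and $\chi\in\cX_k$. Let $q$ be the least integer with $M^q\ge r^{-8}$, and let $n_*=l+k+\max_Yn(y)$. For $j\ge0$ put
$$b=b(j)=\Bigl\lfloor\frac j{q+1}\Bigr\rfloor,\qquad
I_j=\begin{cases}r^{1+\kappa}&\text{if }j\equiv q\pmod{q+1},\\ \sigma/4&\text{otherwise.}\end{cases}$$
We always have $j-b\ge j/2$. In the first case also $j-b\ge q$, while $I_j^{-2}\le r^{-4}\le M^{q/2}$. Therefore, in both cases,
\begin{equation}\label{decay}
I_j^{-2}M^{b-j}\le16\sigma^{-2}M^{-j/4}.
\end{equation}

\emph{Step 2: the trees.} An \emph{$m$-tree} is a finite rooted tree with all leaves at level $m(q+1)$, together with a probability measure $\mu$ on the leaves and a point $x_v\in T\cap U$ for each vertex $v$, the root carrying $z$. We write $\mu(v)$ for the measure of the leaves descending from $v$. For vertices $v$ of level $j$ we require:
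\begin{itemize}
\item[(T1)] the points $x_v$ are distinct;
\item[(T2)] if $v'$ is a child of $v$, then $0<|x_v-x_{v'}|\le2^{1-j}\rho$ and $I(x_v,x_{v'})\ge(1+2^{-j})I_j$;
\item[(T3)] $\mu(v)\le2^bN^{-b}M^{b-j}$;
\item[(T4)] $n(x_v)$ takes at most $N^b$ values, none of them greater than $jn_*$.
\end{itemize}
The root alone is a $0$-tree. In Steps 3 and 4 we turn an $m$-tree into an $(m+1)$-tree. All constants are independent of $m$ and $r$.

\emph{Step 3: pulling a tree back.} Fix $y\in Y$ and put $n=n(y)$. For $\chi\in\cX_k$ we define points $x_v^\chi\in f^{-n}(\chi(x_v))$ recursively, starting with $y_\chi$ at the root. Let $v$ be a vertex of level $j$, not a leaf, for which $x_v^\chi$ has been defined. Call $v$ \emph{bad} for $\chi$ if
$$S_n(x_v^\chi)>c_1\e_jI_j^2\qquad\text{or}\qquad r(x_v^\chi)>c_22^{-j}I_jR,$$
where $c_2>0$ is a small constant. We discard bad vertices together with their descendants.

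Let $v$ be not bad and let $v'$ be a child of $v$. By (T2) and \eqref{univalent},
$$I(\chi(x_v),\chi(x_{v'}))\ge(1-\e_j)(1+2^{-j})I_j\ge I_j.$$
Lemma \ref{shadow} with $\theta=\e_j$ provides $x^\chi_{v'}$, and
\begin{equation}\label{edge}
I(x_v^\chi,x_{v'}^\chi)\ge(1-\e_j)^2(1+2^{-j})I_j,\qquad|x_v^\chi-x_{v'}^\chi|\le2^{-j}R/4.
\end{equation}
The second inequality follows from \eqref{Ibounds} if $c_2$ is small enough. Consequently all the points $x_v^\chi$ lie in $\D(y,R)\subset U$. Moreover, by Lemmas \ref{chi} and \ref{shadow}, at level $j$ we have
$$\log\frac1{d(f^i(x_v^\chi))}\le D(y)+k\log C_1+j\preceq r^{-\e}+j\qquad(0\le i<n).$$

We now count the bad pairs $(\chi,v)$ of level $j$. Different branches $\chi$ have disjoint images, so by (T1) the points $\chi(x_v)$ are distinct. Fix the value of $n(x_v)$. Then the points $f^i(x_v^\chi)$, $0\le i<n$, are distinct for distinct triples $(\chi,v,i)$. Hence (T4) and \eqref{logarea} give
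$$\sum_{\chi,v}S_n(x_v^\chi)\preceq N^b(r^{-\e}+j).$$
So there are $\preceq2^jI_j^{-2}N^b(r^{-\e}+j)$ bad pairs of the first kind. By \eqref{count} there are $\preceq4^jI_j^{-2}$ of the second kind. Using (T3), \eqref{decay} and $M\ge16^4$, we obtain
$$\sum_{\chi\in\cX_k}\ \sum_{v\text{ bad for }\chi}\mu(v)\preceq\sigma^{-2}\sum_{j\ge0}8^jM^{-j/4}(r^{-\e}+j)\preceq\sigma^{-2}r^{-\e}.$$
By \eqref{k}, if $r$ is small, there is $\chi=\chi(y)$ for which the surviving leaves have measure at least $1/2$. Let $\mathcal T_y$ be the tree formed by these leaves and their ancestors, with the points $x_v^\chi$ and the conditional measure.

\emph{Step 4: the new tree.} Its vertices of level $j\le q$ are the words $w\in\{1,\dots,M\}^j$, with points $\psi_w(z)$, where $\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_j}$. To each word $w$ of length $q$ we attach, for every $y\in Y$, the root of a copy of $\mathcal T_y$, whose points are replaced by their images under $\psi_w$. The measure chooses $w$ and $y$ uniformly, and then a leaf of $\mathcal T_y$.

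Properties (T3) and (T4) are immediate. Property (T1) holds because the images of the $\psi_w$ are disjoint, and so are the disks $\D(y,R)$. The bounds on the lengths in (T2) follow from $|\psi_i'|\le1/2$ and \eqref{edge}.

For the invariants, note that $I(z,\psi_i(z))\ge\sigma$ and $I(z,y_\chi)\ge r(y_\chi)\ge4r^{1+\kappa}$. By \eqref{univalent}, this gives (T2) for $j\le q$. An old edge starting at level $j$ now starts at level $j+q+1$. By \eqref{edge} and \eqref{univalent}, its invariant is at least
$$(1-\e_j)^3(1+2^{-j})I_j\ge(1+2^{-j-1})I_j.$$
Since $I_{j+q+1}=I_j$, this completes (T2). So $m$-trees exist for all $m$.

\emph{Step 5: conclusion.} By (T1) and (T3), the leaves of an $m$-tree carry at least $(M^qN/2)^m$ distinct points $x$. By (T4), they satisfy $n(x)\le m(q+1)n_*$. By (T2), \eqref{Ibounds} and the choice of $\sigma$, they also satisfy $r(x)\ge\lambda^m$, where
$$\lambda=c_0^2r^{1+\kappa}\sigma^{(1+\eta)q}\ge c_0^2r^{1+\kappa}(Mr^{-8})^{-(1+\eta)/h_0}.$$
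Thus $\lambda^{t'}M^qN/2\succeq r^E$, with a constant independent of $r$. By \eqref{E}, this number exceeds $1$ for small $r$. Then the sum of $r(x)^{t'}$ over $n(x)\le m(q+1)n_*$ grows exponentially in $m$. As $t'>h$, this contradicts Fact \ref{pressure}.
\end{proof}

\subsection{The series weighted by depth}

\begin{prop}\label{weighted}
For every admissible $z$ and every $t>h$ there is $A>0$ such that $\sum_{y\in T}r(y)^tD(y)^{-A}<\infty$.
\end{prop}

\begin{proof}
By Fact \ref{lift}, convergence does not depend on the choice of $z$ within a Fatou component. It also passes from an admissible point to its iterated preimages. So it suffices to treat one admissible point of $\Omega$.

Let $h<t_1<t_2<t$. Apply Proposition \ref{shallow} to $t_1$, and put $A=2/\e$. Consider the points $y\in T\cap U'$ with $r\le r(y)<2r$. Those with $D(y)\le r^{-\e}$ number at most $r^{-t_1}$. The others number $\preceq r^{-2}$ and satisfy $D(y)^{-A}\le r^2$. Summing over dyadic $r$, we find
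$$\sum_{y\in T\cap U'}r(y)^{t_2}D(y)^{-A}<\infty.$$
Choose $l$ with $f^l(U')\supset\J_f$. All but finitely many $y\in T$ have a preimage $y^*\in U'$ under $f^l$. We have $r(f^i(y^*))\succeq r(y)$ for $0\le i\le l$. So \eqref{basic} gives $D(y^*)\preceq D(y)(1+|\log r(y)|)$, and hence
$$r(y)^tD(y)^{-A}\preceq r(y^*)^{t_2}D(y^*)^{-A}.\qedhere$$
\end{proof}

\section{The depth of an orbit}\label{s4}

The goal of this section is the following a priori bound.

\begin{prop}\label{depth}
Let $z$ be admissible and $\e>0$. Then $D(y)\preceq(n(y)/r(y))^\e$ for all $y\in T\setminus\{z\}$.
\end{prop}

Fix $y\in T\setminus\{z\}$ and write
$$n=n(y),\qquad y_j=f^j(y),\qquad r_j=r(y_j),\qquad H=2+|\log r(y)|+\log n.$$
No constant below depends on $y$.

\subsection{Metrics with cusps}
Let $F$ consist of $\infty$ and a repelling cycle of period at least two. We first show that an orbit cannot be both strongly contracted and far from its own past.

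\begin{lem}\label{gap}
For $0\le k\le n$ we have $\dist\bigl(y_k,F\cup\{y_0,\dots,y_{k-1}\}\bigr)\le e^{CH}r_k$.
\end{lem}

\begin{proof}
Let $E=F\cup\{y_0,\dots,y_k\}$ and $\kappa_j=\dist(y_j,E\setminus\{y_j\})$. Let $Z$ consist of the critical values and $f(y_k)$; it contains none of $y_0,\dots,y_k$. Let $\varrho$ and $\hat\varrho$ be the hyperbolic densities of $\hat\C\setminus E$ and $\hat\C\setminus(E\cup Z)$. Near $y_j$,
$$\varrho(x)^{-1}=|x-y_j|\Bigl(\log\frac{a_j}{|x-y_j|}+o(1)\Bigr),$$
and similarly for $\hat\varrho$ with a number $\hat a_j\le a_j$. Comparison with a punctured disk and with a twice punctured plane gives $a_j\asymp\kappa_j$. Put $g_j=\log(a_j/\hat a_j)$. Since $f(E)\subset E\cup Z$ and $f$ is a covering over $\hat\C\setminus(E\cup Z)$, we have $f^*\hat\varrho\ge\varrho$. Hence $\hat a_{j+1}\le|f'(y_j)|a_j$, that is,
\begin{equation}\label{cusp}
\frac{a_j}{r_j}\ge e^{-g_{j+1}}\frac{a_{j+1}}{r_{j+1}}\qquad(0\le j<k).
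\end{equation}

The cusps $y_j$ have pairwise disjoint standard neighbourhoods $N_j$. Each is a half-cylinder $\{u>2\pi\}$ of circumference $2\pi$ with density $1/u$. Suppose that $N_j\cap Z=\emptyset$, and let $m(u)$ be the mean of $\log(\hat\varrho/\varrho)$ over the circle at height $u$. The curvature equation gives $m''\ge2m/u^2$, and $um(u)\to g_j$ as $u\to\infty$. So $\phi=um$ is bounded and $\phi'/u^2$ is non-decreasing. This forces $\phi'\le0$, whence $m\ge g_j/u$. Therefore
$$\int_{N_j}(\hat\varrho^2-\varrho^2)\ge2\pi\int_{2\pi}^\infty\frac{2m(u)}{u^2}\,du\ge\frac{g_j}{2\pi}.$$
By the Gauss--Bonnet formula, $\int(\hat\varrho^2-\varrho^2)\le2\pi\#Z$. Thus the sum of $g_j$ over all such $j$ is bounded.

Call the step from $j$ to $j+1$ \emph{regular} if $N_{j+1}\cap Z=\emptyset$ and $\dist(y_j,\Crit(f))\ge\kappa_j/2$. The disks $\D(y_j,\kappa_j/2)$ are disjoint, so the number of irregular steps is bounded. If all steps from $a$ to $b$ are regular, then \eqref{cusp} gives
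\begin{equation}\label{run}
\frac{d(y_j)}{r_j}\succeq\frac{\kappa_j}{r_j}\succeq\frac{\kappa_b}{r_b}\qquad(a\le j<b).
\end{equation}

We shall construct disks $B_j=\D(y_j,w_jr_j)$ with $f(B_j)\subset B_{j+1}$, going backwards from $w_k=\kappa_k/r_k$. Any such disks satisfy
\begin{equation}\label{chain}
w_ir_i\le2\kappa_i.
\end{equation}
Indeed, $B_i$ contains no point of $F$ and no $y_j$ with $j<i$, because $f^{k-i}$ would send it to a point of $E\setminus\{y_k\}$ in $B_k$. Suppose that $|y_j-y_i|<w_ir_i/2$ with $i<j\le k$. Since $y_i\notin B_j$, we get $B_j\subset B_i$ and $f^{j-i}(B_i)\subset B_i$. This is impossible, as the orbit of $y_i$ tends to $\infty$.

Let $\theta>0$ be a small constant. On a maximal run of regular steps from $a$ to $b$, put
$$w_j=\theta w_b\,n^{-1}(1+1/n)^{j-b}\qquad(a\le j<b).$$
By \eqref{run} and \eqref{chain}, the radius of $B_j$ is $\preceq\theta d(y_j)/n$. So $|f'|\le(1+1/n)|f'(y_j)|$ on $B_j$, which gives the required inclusions. Also $w_a\succeq w_b/n$.

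At an irregular step with $w_{j+1}\ge1$, put $w_j=\theta w_{j+1}^{1/p}$, where $p=2\deg f$. Since $|f'(y_j)|\succeq d(y_j)^{p-2}$, we have $r_j^p\preceq r_{j+1}$. By \eqref{chain}, the radius of $B_j$ is then $\preceq\theta$, so $B_j$ stays away from the poles. By \eqref{basic}, $|f'|\preceq(1+w_j)^{p-2}|f'(y_j)|$ on $B_j$, and again $f(B_j)\subset B_{j+1}$.

The construction either stops at some $w_j<1$ or reaches $w_0\le2\kappa_0/r_0\preceq1/r(y)$. It involves a bounded number of runs and of irregular steps. In both cases $w_k\le e^{CH}$.
\end{proof}

Fix a large disk $W$ centered at $0$, with no critical value on its boundary, such that $W'=f^{-1}(W)$ is relatively compact in $W$ and $\overline T\subset W'$. Below, $c$ ranges over the critical points in $W'$, and $m_c$ is the local degree at $c$. Let $i_0$ be a large constant, and put
$$Q_i(c)=\{x:e^{-i-1}<|x-c|\le e^{-i}\},\qquad n_i(c)=\#\{j<n:y_j\in Q_i(c)\}.$$
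Let $X_c$ be the largest $i\ge i_0$ with $n_i(c)>0$, and $X_c=i_0$ if there is none. Then $D(y)\preceq\max_cX_c$.

Suppose that $n_{i'}(c)=0$ for $i\le i'<i+g$, where $i_0\le i$ and $i+g\le X_c$. The first point $y_k$ with $|y_k-c|\le e^{-i}$ then has $r_k\preceq e^{-i-g}$, and its distance to $F$ and to the earlier points is $\succeq e^{-i}$. By Lemma \ref{gap}, $g\preceq H$. In particular $X_c\preceq nH$, and so $\log X_c\preceq H$.

Call an index $i\ge i_0+4$ \emph{balanced} for $c$ if $n_i(c)>0$ and $n_{i'}(c)\le2n_i(c)$ whenever $|i'-i|\le4$. Starting from any $i$ with $n_i(c)>0$, we can move at most $\log_2n$ times to an index within distance $4$ whose count is more than twice as large. Hence there is an integer $L\asymp H$ such that
\begin{equation}\label{blocks}
\text{any $L$ consecutive integers in $[i_0,X_c]$ include a balanced index.}
\end{equation}

\subsection{Metrics with cone points}
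Say that $c$ is \emph{$N$-rich beyond} an integer $x\ge i_0$ if there are $4m_c+4$ intervals of indices in $[x,\infty)$, any two separated by at least two indices, on each of which $\sum n_i(c)\ge N$. Let $\lambda_c(N)=X_c-x$ for the largest such $x$, and $\lambda_c(N)=X_c$ if there is none. The function $\Lambda(N)=\max_c\lambda_c(N)$ is non-decreasing.

\begin{lem}\label{cones}
For every $N\ge1$, the number of pairs $(c,i)$ with $i$ balanced for $c$ and $N\le n_i(c)<2N$ is $\preceq H+\Lambda(150N)$.
\end{lem}

We recall some standard facts on metrics of curvature $-1$ with cone points; see \cite{He}. Let $G$ be the Green function of $W$, with singularity $\log(1/|x-a|)$, and let $\cG\nu=\int G(\cdot,a)\,d\nu(a)$. Let $\nu$ be a signed measure with finite support in $W'$ and all atoms at most $1/2$, and let $\beta_0\ge0$. The problem
$$\Delta u=e^{2u}-2\pi\nu\ \text{ in }W,\qquad u=\beta_0\ \text{ on }\partial W$$
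has a unique solution $u_\nu$ with $u_\nu-\cG\nu$ continuous. It lies above subsolutions and below supersolutions, and it increases with $\nu$. We write
$$u_\nu^*(a)=\lim_{x\to a}\bigl(u_\nu(x)+\nu(\{a\})\log|x-a|\bigr).$$
If $\D(a,\rho)\subset W$ contains no positive atom, except possibly $a$, then comparison with the complete metric of this disk having the same cone point at $a$ gives
\begin{equation}\label{upper}
u_\nu^*(a)\le\log(2m)+m\log(1/\rho),\qquad m=1-\nu(\{a\}).
\end{equation}
For $\beta\le\beta_0$, the right-hand side of the next inequality is a subsolution, so
\begin{equation}\label{lower}
u_\nu\ge\cG\nu+\beta-\tfrac1{2\pi}\,\cG\bigl(e^{2\cG\nu+2\beta}\,d\!\area\bigr).
\end{equation}
By \eqref{upper}, we can fix $\beta_0$ so large that $u_\nu\le\beta_0+\log|f'|$ on $\partial W'$ whenever the positive atoms of $\nu$ lie in $T$.

\begin{proof}[Proof of Lemma \ref{cones}]
Put $\alpha=1/(300N)$ and
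$$\mu=\alpha\sum_{j<n}\delta_{y_j},\qquad\cR=\sum_c(m_c-1)\delta_c.$$
Near each $c$ choose a local automorphism $\iota\ne\mathrm{id}$ with $f\circ\iota=f$. Since $i_0$ is large, it maps $Q_i(c)$ into $Q_{i-1}(c)\cup Q_i(c)\cup Q_{i+1}(c)$ for $i\ge i_0$. Let $\mu'$ have an atom $\alpha$ at $\iota(y_j)$ for every $y_j$, $j<n$, lying in one of these $Q_i(c)$. These atoms belong to $T$. They are off the orbit of $y$, because $f$ is injective on this orbit. Define
$$u=u_{\mu-\cR},\qquad g=u_{\mu+\alpha\delta_z}-u,\qquad\gamma=u_{\mu+\mu'-\cR}-u,\qquad\varphi=u-u_{\mu/2-\cR}.$$
The last three functions are non-negative and vanish on $\partial W$. We think of $g$ as the loss caused by the critical points, and of $\gamma$ as the gain caused by the points $\iota(y_j)$.

\emph{Step 1: the gain is bounded by the loss.} On $W'$, the function $u_{\mu+\alpha\delta_z}\circ f+\log|f'|$ solves the curvature equation with the measure $f^*(\mu+\alpha\delta_z)-\cR\ge\mu+\mu'-\cR$. By the choice of $\beta_0$, it is at least $u+\gamma$. At $y_j$, $j<n$, this reads
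$$u^*_{\mu+\alpha\delta_z}(y_{j+1})+(1-\alpha)\log|f'(y_j)|\ge u^*(y_j)+\gamma(y_j).$$
Summing over $j$, we obtain
$$\sum_{j<n}\gamma(y_j)\le(1-\alpha)\log\frac1{r(y)}+\sum_{j<n}g(y_j)+u^*_{\mu+\alpha\delta_z}(z)-u^*(y_0).$$
As $z$ is isolated in $T$, \eqref{upper} gives $u^*_{\mu+\alpha\delta_z}(z)\le C$. Apply \eqref{lower} with $\nu=\alpha\delta_{y_0}-\cR$ and $\beta=0$. Since $d(y_0)\succeq r(y)$, it gives $u^*(y_0)\ge-CH$. Hence
\begin{equation}\label{balance}
\int\gamma\,d\mu\le CH+\int g\,d\mu.
\end{equation}

\emph{Step 2: the loss.} We have
$$-\Delta g=2\pi(\cR+\alpha\delta_z)-e^{2u}(e^{2g}-1),\qquad-\Delta\varphi=\pi\mu-e^{2u}(1-e^{-2\varphi}).$$
The symmetry of $G$ gives $\int g\,\Delta\varphi=\int\varphi\,\Delta g$. Since $g(1-e^{-2\varphi})\le2g\varphi\le\varphi(e^{2g}-1)$, it follows that
\begin{equation}\label{green}
\int g\,d\mu\le2\int\varphi\,d(\cR+\alpha\delta_z).
\end{equation}
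By \eqref{upper} and the inequality $u_{\mu/2-\cR}\ge u_{-\cR}$, we have $\varphi(z)\le C$. In the same way, writing $m=m_c$,
$$u^*(c)\le mX_c+C,\qquad u^*_{\mu/2-\cR}(c)\ge-C.$$
We claim that if $c$ is $150N$-rich beyond $x$, then
\begin{equation}\label{rich}
u^*_{\mu/2-\cR}(c)\ge mx-\tfrac12\log x-C.
\end{equation}
These bounds give $\varphi(c)\preceq H+\lambda_c(150N)$ in all cases, and so
\begin{equation}\label{loss}
\int g\,d\mu\preceq H+\Lambda(150N).
\end{equation}

To prove \eqref{rich}, translate $c$ to $0$ and put $\rho=e^{-x}$. Choose $\mu_0\le\mu/2$ consisting of a mass $1/4$ in each of the $4m+4$ annuli that correspond to the intervals in the definition of richness. Let $\nu=\mu_0-\cR$, and let $U_*$ be the limit of $\cG\nu(\xi)-(m-1)\log|\xi|$ at $0$. Then $U_*\ge(m+1)x-C$. So $\beta=mx-\frac12\log x-U_*$ is negative, since $i_0$ is large. On $W$,
$$e^{2\cG\nu(\xi)+2\beta}\preceq x^{-1}\rho^{-2m}|\xi|^{2m-2}\,\Pi(\xi),\qquad\Pi(\xi)=\exp\Bigl(2\int\log\frac{|a|}{|\xi-a|}\,d\mu_0(a)\Bigr).$$
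If $|\xi|\ge2\rho$, then $\Pi(\xi)\le(2\rho/|\xi|)^{2m+2}$. For any $\xi$, at most one of the annuli contains points $a$ with $|\xi-a|<|a|/2$. So Jensen's inequality gives
$$\Pi(\xi)\preceq1+\int(\rho/|\xi-a|)^{1/2}\,d\mu_0(a).$$
Use the first bound for $|\xi|\ge2\rho$ and the second for $|\xi|<2\rho$. Integrating against $G(0,\xi)$, we see that the last term of \eqref{lower} is bounded at $0$. Thus $u_\nu^*(0)\ge U_*+\beta-C$, which proves \eqref{rich}.

\emph{Step 3: the gain.} Let $(c,i)$ be one of the pairs to be counted. Let $Q^{(e)}$ be the interior of the union of the $Q_{i'}(c)$ with $|i'-i|\le e$, and rescale these annuli to unit size. Since $i$ is balanced, $(\mu+\mu')(Q^{(3)})\le64\alpha N<1/4$. Write $u+\gamma=v_1+v_2$ on $Q^{(3)}$, where
$$v_1(x)=\int_{Q^{(3)}}\log\frac{\operatorname{diam}Q^{(3)}}{|x-a|}\,d(\mu+\mu')(a)\ge0.$$
Then $\Delta v_2\ge e^{2v_2}$, so $v_2\le C$ on $Q^{(2)}$ by Ahlfors' lemma. By Jensen's inequality, $K=2e^{2(u+\gamma)}$ is bounded in $L^2(Q^{(2)})$ by an absolute constant. On $Q^{(2)}$ we have
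$$-\Delta\gamma=2\pi\mu'-e^{2(u+\gamma)}(1-e^{-2\gamma})\ge2\pi\mu'-K\gamma.$$
Let $G_0$ and $G_K$ be the Green functions of $-\Delta$ and $-\Delta+K$ on $Q^{(2)}$. As $\gamma\ge0$, we get $\gamma\ge2\pi\int G_K(\cdot,a)\,d\mu'(a)$. The classical estimate (see \cite{GH})
$$G_K(x,a)\ge G_0(x,a)\exp\Bigl(-\frac1{G_0(x,a)}\int G_0(x,\xi)K(\xi)G_0(\xi,a)\,d\!\area(\xi)\Bigr)$$
and the Cauchy--Schwarz inequality show that $G_K\succeq1$ for $x,a$ in the closure of $Q^{(1)}$. This closure has $\mu'$-measure at least $\alpha N=1/300$. Hence $\gamma\succeq1$ on $Q_i(c)$, and $\int_{Q_i(c)}\gamma\,d\mu\succeq1$.

The annuli $Q_i(c)$ are disjoint, so the lemma follows from \eqref{balance} and \eqref{loss}.
\end{proof}

\subsection{Proof of Proposition \ref{depth}}
We claim that for $N\ge1$ and $\ell\ge H$,
\begin{equation}\label{step}
\Lambda(150N)\le\ell\quad\Longrightarrow\quad\Lambda(150\ell N)\le CH^2\ell.
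\end{equation}
The counts $n_i(c)$ fall into $\preceq H$ dyadic classes. By Lemma \ref{cones}, there are therefore $\preceq H\ell$ balanced indices with $n_i(c)<N$. Fix $c$ and cut $[i_0,X_c]$ into blocks of $L$ integers, starting from $X_c$. Let $C'$ be a large constant. If there are fewer than $C'H\ell$ blocks, then $\lambda_c(150\ell N)\le X_c\preceq H^2\ell$.

Otherwise, by \eqref{blocks}, at least $(4m_c+4)(150\ell+2)$ of the first $C'H\ell$ blocks contain an index with $n_i(c)\ge N$. Group them into $4m_c+4$ intervals, each containing at least $150\ell$ such blocks, and leave out one block between consecutive intervals. This shows that $\lambda_c(150\ell N)\le C'H\ell L$, and proves \eqref{step}.

The same grouping gives $\Lambda(150)\preceq H$, since every block contains an index with $n_i(c)\ge1$. Start with $N=1$ and $\ell=CHn^{\e/2}$, and apply \eqref{step} $k=\lceil2/\e\rceil$ times. Each application multiplies $N$ by at least $n^{\e/2}$, so we end with $N\ge n$. No critical point is then $150N$-rich, and $\Lambda(150N)=\max_cX_c$. Therefore
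$$D(y)\preceq\max_cX_c\preceq H^{2k+1}n^{\e/2}\preceq(n/r(y))^\e.\qed$$

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{series}]
Choose $p$ such that all attracting periodic points are fixed by $f^p$. Passing to $f^p$ changes neither $h$ nor $P$, and it increases $\depth$ by at most a constant. Each series for $f$ at $z$ is thus bounded by a constant times the sum of the corresponding series for $f^p$ at the points of $f^{-i}(z)$, $0\le i<p$, up to finitely many terms. So we may assume that $z$ is attracted to a fixed point, which we place at $\infty$. By Koebe's theorem we may move $z$ slightly and assume that it is admissible.

On $T$ the Euclidean and spherical metrics are comparable. The critical points of the Fatou set are at a positive distance from $T$, so $D(y)\preceq\depth(y)$. Thus (2) follows from Proposition \ref{weighted}.

For (1), take $h<t_1<t$ and let $A$ be given by Proposition \ref{weighted} for $t_1$. By Proposition \ref{depth}, $D(y)^A\preceq(n(y)/r(y))^{\e'}$ with $\e'=\min\{\e,t-t_1\}$. Hence $n(y)^{-\e}r(y)^t\preceq r(y)^{t_1}D(y)^{-A}$, which is summable.
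\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{further}]
Since $h\le\HD(\J_f)\le\underline{\BD}(\J_f)$, only upper bounds for the box dimensions are needed. We may assume that $h<2$. Fix $t\in(h,2)$ and $\e>0$.

Changing $V$ changes $\tau$ by a bounded amount. So we may assume that $f(\overline V)\subset V$ and that $V$ contains the part of $P$ lying in the attracting basins. The compact set $K=\overline{f^{-1}(V)}\setminus V$ lies in these basins and misses $P$. Cover it by finitely many disks, centered at points $z_i\in K$, whose doubles have the same two properties. Let $\mathcal T$ be the union of the trees of preimages of the $z_i$, with $n(y)$ and $r(y)$ defined as before in the spherical metric.

The orbit of a point $x$ with $0<\tau(x)<\infty$ is in $K$ at time $\tau(x)-1$. So $x$ lies in the pullback of one of our disks around a point $y\in\mathcal T$ with $n(y)<\tau(x)$. By Koebe's theorem this pullback has area $\preceq r(y)^2$, and
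$$r(y)\preceq\dist(x,\J_f),\qquad\depth(y)\le\depth(x)+C.$$

Let $\J(r)$ be the $r$-neighbourhood of $\J_f$, with $r$ small. By Theorem \ref{series}(1), for every $n\ge1$,
$$\area\J(r)\preceq\area(A_n)+\sum_{\substack{y\in\mathcal T\\ r(y)\preceq r,\ n(y)<n}}r(y)^2\preceq\area(A_n)+r^{2-t}n^\e.$$
If $\area(A_n)\preceq n^{-a}$ and $r\asymp n^{-a/2}$, this gives $\area\J(r)\preceq r^{2-t-2\e/a}$. When the hypothesis holds for all $n$, the upper box dimension of $\J_f$ is therefore at most $t+2\e/a$. When it holds for infinitely many $n$, the lower box dimension is at most $t+2\e/a$. Letting $\e\to0$ and $t\to h$ proves Theorem \ref{main}.

Under the hypotheses of Theorem \ref{further}, almost every point has $\tau<\infty$. In case (1), every $y\in\mathcal T$ satisfies $n(y)\le\tau(y)\preceq r(y)^{-B}$. Theorem \ref{series}(1) then shows that $\sum_{\mathcal T}r(y)^t<\infty$ for every $t>h$, and so $\area\J(r)\preceq r^{2-t}$. In case (2), Theorem \ref{series}(2) gives
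$$\area\J(r)\preceq\area\{\depth>\ell\}+r^{2-t}\ell^A.$$
With $\ell=r^{-\e/A}$ and $B=2A/\e$, the right-hand side is $\preceq r^{2-t-\e}$. In both cases the upper box dimension of $\J_f$ is at most $h$.
\end{proof}

\end{document}
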